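\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\Q{\mathbf{Q}}
\def\cE{\mathcal{E}}
\def\cB{\mathcal{B}}
\def\cN{\mathcal{N}}
\def\eps{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title{Integers without two close divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Erd\H{o}s conjectured, and Maier and Tenenbaum proved, that almost every integer has divisors $d,d'$ with $d<d'<2d$. We show that the number of exceptions up to $x$ is asymptotic to
\[
f\Big(\frac{\log\log x}{\log 3}\Big)\frac{x}{(\log x)^{\beta}(\log\log x)^{3/2}},
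\]
where $\beta=1-(1+\log\log3)/\log 3\approx 0.00415$ and $f$ is positive, continuous and periodic. The previous upper bound was $x\exp(-c\sqrt{\log\log x})$.
\end{abstract}

\maketitle

\section{Introduction}

Fix $\rho>1$. Let $\cE$ be the set of positive integers having no divisors $d,d'$ with $d<d'<\rho d$, and let $E(x)$ count the elements of $\cE$ up to $x$. A conjecture of Erd\H{o}s~\cite{Er} from 1948, proved by Maier and Tenenbaum~\cite{MT}, states that $E(x)=o(x)$. How large is $E(x)$?

Much more is now known about close divisors of \emph{typical} integers; see \cite{EH,RST} for pairs of divisors and \cite{FGK,HZ,MS} for larger clusters. The exceptional set is less well understood. The best bounds we know of are those of Stef's 1992 thesis, which are recorded in Tenenbaum's survey~\cite{Te}. Put
\[
\lambda=\frac1{\log3},\qquad \beta=1-\frac{1+\log\log 3}{\log 3}.
\]

\begin{theorem}[Stef~\cite{St}]
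For $\rho=2$ there is a constant $c>0$ such that
\[
x(\log x)^{-\beta+o(1)}\ll E(x)\ll x\exp\big(-c\sqrt{\log\log x}\big).
\]
\end{theorem}

The upper bound here does not save any power of $\log x$. We close the gap, and obtain an asymptotic formula. Write
\[
\Phi(x)=\frac{x}{(\log x)^{\beta}(\log\log x)^{3/2}}.
\]

\begin{theorem}\label{main}
For each $\rho>1$ there is a continuous function $f:\R/\Z\to(0,\infty)$ such that, as $x\to\infty$,
\[
E(x)=\big(f(\lambda\log\log x)+o(1)\big)\Phi(x).
\]
\end{theorem}

We do not determine whether $f$ is constant.

To explain the shape of the answer, suppose that $n$ has prime factors $p_1<p_2<\cdots$. There are $3^j$ sums $\sum_{i\le j}\eps_i\log p_i$ with $\eps_i\in\{-1,0,1\}$, and they typically have size about $\log p_j$. If none of the nontrivial sums is to be small, we expect to need $3^j\ll\log p_j$ for every $j$. This asks a random walk to stay on one side of a barrier, and about $\Phi(x)$ integers up to $x$ comply. However, moving the barrier by $s$ primes multiplies their number by roughly $(\log3)^s$. So we must show that an integer which crosses the barrier by $s$ primes lies in $\cE$ with probability appreciably smaller than $(\log 3)^{-s}$.

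Our starting point is the argument by which Eberhard, Ford and Green~\cite{EFG} showed that three random permutations do not invariably generate the symmetric group, an argument itself modeled on~\cite{MT}. In a Poisson model, having first constrained the number of points at each scale, they bound the size of a random sumset from below by the reciprocal of a squared $L^2$ norm. They then expose a few further points, which have a fair chance of landing in that sumset. In~\cite{EFG} this is repeated at widely separated scales. We do it at \emph{every} point, and show that the expected growth of the $L^2$ norm is paid for by the chance of creating two close divisors. This yields a supermartingale, and a penalty of $3^{-s/11}$ for crossing the barrier by $s$ primes. The upper bound, proved in Section~\ref{sec:upper}, then rests on the inequality $3^{1/11}>\log 3$.

Section~\ref{sec:lower} contains the matching lower bound. In Section~\ref{sec:limit} we obtain the asymptotic formula by proving a Poisson law for the close pairs of divisors that involve the largest primes.

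Several other ideas are borrowed. A barrier, with the resulting exponent $3/2$, is central to Ford's work~\cite{Fo} on integers with a divisor in a given interval. A periodic factor, arising from the two ends of a conditioned walk and a Poisson approximation, appears in Green and Sawhney's formula~\cite{GS} for the proportion of permutations fixing a set of given size. Poisson laws for signed sums were obtained by counting sign matrices of low rank in~\cite{BCP}.

Apart from the prime number theorem with its classical error term and textbook probability, we quote only one result. Under the probability measure $\Q$, let $b_1,b_2,\dots$ be independent Poisson variables of mean $1$, and put
\[
S_i=i-(b_1+\dots+b_i).
\]
This is an aperiodic walk on $\Z$ with mean zero and finite variance, so the standard ballot estimates apply to it. See \cite[Section 2]{AS} for the inequality below and \cite[Section 4]{CC} for the limit.

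\begin{lemma}\label{ballot}
For integers $u,w\ge0$ and $L\ge1$ let
\[
q_L(u,w)=\Q(u+S_i\ge0\text{ for all }i\le L,\ u+S_L=w).
\]
Then $q_L(u,w)\ll(u+1)(w+1)L^{-3/2}$ uniformly. For fixed $u$ and $w$, the quantity $L^{3/2}q_L(u,w)$ tends to a positive limit as $L\to\infty$.
\end{lemma}

\subsection*{Notation}
We put $h=\log\rho$ and $X=\log x$, and take $x$ to be large. Implied constants may depend on $\rho$. The Lebesgue measure of $D\subset\R$ is $|D|$, and $\omega(m)$ is the number of distinct primes dividing $m$. We often use the fact that every divisor of an element of $\cE$ lies in $\cE$.

\section{Too many prime factors force close divisors}\label{sec:upper}

If $p_1<p_2<\cdots$ are the primes dividing $m$, define the \emph{excess} of $m$ to be the largest of $0$ and the numbers $j-\lambda\log\log p_j$. This section is devoted to the following estimate.

\begin{proposition}\label{upper}
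Uniformly for $s\ge0$,
\begin{equation}\label{logsum}
\sum_{\substack{m\in\cE,\ m\le x\\ m\text{ has excess}\,\ge s}}\frac1m\ll e^{-s/200}X^{1-\beta}(\log X)^{-3/2}.
\end{equation}
Moreover $E(x)\ll\Phi(x)$.
\end{proposition}

We work first in a model. Let $t_1<t_2<\cdots$ be a Poisson process of rate $1$ on $(0,\infty)$, with counting function $N(t)$, and put $a_j=e^{t_j}$. Fix $\eta>0$, on which implied constants may depend. Call $a_1,\dots,a_k$ \emph{separated} if $|\sum_j\eps_ja_j|>\eta$ for every nonzero $\eps\in\{-1,0,1\}^k$. For $T\ge2$ and an integer $u\ge1$, define the event
\[
\cB_u=\{N(t)\le u+\lambda t\text{ for all }t\le T\}.
\]

\begin{lemma}\label{barrier}
We have $\P(\cB_u)\ll u(\log3)^ue^{-\beta T}T^{-3/2}$.
\end{lemma}

\begin{proof}
Let $L=\lfloor\lambda T\rfloor$, and let $b_i$ be the number of points in $((i-1)\log3,i\log3]$. Since $e\log3=3^{1-\beta}$, the law of $(b_1,\dots,b_L)$ has density $3^{-\beta L}\lambda^{S_L}$ with respect to $\Q$. On $\cB_u$ we have $S_i\ge-u$ for $i\le L$. Hence
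\[
\P(\cB_u)\le3^{-\beta L}\sum_{w\ge0}\lambda^{w-u}q_L(u,w),
\]
and Lemma~\ref{ballot} gives the result.
\end{proof}

Although $\cB_u$ is a rare event, conditioning on it has little effect on a single step taken away from the barrier.

\begin{lemma}\label{step}
Let $k\ge1$. Condition on $\cB_u$ and on $t_1,\dots,t_k$, and suppose that $k-\lambda t_k\le u-101$. Then for some $\kappa\in(0,1]$ the density $w$ of $a_{k+1}$ satisfies
\begin{equation}\label{shape}
\frac{\kappa}{a_k}y^{-2}\le w(a_ky)\le\frac\kappa{a_k}y^{-1.9}\qquad(y>1).
\end{equation}
\end{lemma}

\begin{proof}
If $t_k\ge T$ then the conditioning on $\cB_u$ is irrelevant and $w(a_ky)=y^{-2}/a_k$. So assume $t_k<T$. For $t\le T$ put $z_j(t)=u+\lambda t-j$, and let $H_j(t)$ be the probability that $j+N(t')-N(t)\le u+\lambda t'$ for all $t'\in[t,T]$. Thus $H_{j+1}\le H_j$. Where $z_j(t)\ge0$ we have
\[
H_j(t)=e^{t-T}+\int_t^Te^{t-t'}H_{j+1}(t')\,dt',
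\]
and so $H_j'=H_j-H_{j+1}$ almost everywhere. We claim that
\begin{equation}\label{ratio}
z_jH_{j+1}\ge\lambda(z_j-1)H_j\qquad\text{wherever }z_j\ge0.
\end{equation}
This is vacuous for large $j$, and we use downward induction. Write $z=z_j$. The claim is trivial where $z\le1$. On the interval where $z>1$, put $G=zH_{j+1}-\lambda(z-1)H_j$. The inductive hypothesis says that $(z-1)H_{j+2}\ge\lambda(z-2)H_{j+1}$, so
\[
G'=G+\lambda zH_{j+1}-\lambda^2H_j-zH_{j+2}\le\Big(1+\frac\lambda{z-1}\Big)G.
\]
As $G(T)>0$, it follows that $G>0$ on the whole interval. This proves~\eqref{ratio}.

The conditional density of $t_{k+1}$ at $t>t_k$ is $e^{t_k-t}H_{k+1}(t)/H_k(t_k)$, where we read $H_{k+1}(t)=1$ for $t>T$. Its initial value $\kappa$ is at most $1$. Its logarithmic derivative is $-H_{k+2}/H_{k+1}$ before time $T$ and $-1$ afterwards. Since $z_{k+1}\ge100$ and $0.99\lambda>0.9$, this derivative lies in $[-1,-0.9]$ by~\eqref{ratio}. Now substitute $a=e^t$.
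\end{proof}

Given $a_1,\dots,a_k$, let $\mu_k$ be the density of
\[
\zeta_k=\zeta_0+\eps_1a_1+\dots+\eps_ka_k,
\]
where $\zeta_0$ is uniform on $[-\eta,\eta]$, the $\eps_j$ are uniform on $\{-1,0,1\}$, and all are independent. Put
\[
e_k=\int_\R\mu_k^2,\qquad V_k=\frac{\eta^2/2+a_1^2+\dots+a_{k-1}^2}{a_k^2},\qquad U_k=3^k\Big(e_k+\frac{V_k^2}{25a_k}\Big).
\]
The variance of $\zeta_{k-1}/a_k$ is $2V_k/3$. The second term of $U_k$ will take care of steps at which many of the $a_j$ are bunched together. With $\nu_k=\mu_k*\mu_k$, expanding the square gives
\begin{equation}\label{energy}
3e_{k+1}=e_k+\tfrac43\nu_k(a_{k+1})+\tfrac23\nu_k(2a_{k+1}).
\end{equation}
In particular $3^ke_k$ is nondecreasing.

In the next two lemmas $a_1,\dots,a_k$ are fixed, and $a_{k+1}>a_k$ has a density satisfying~\eqref{shape}. We write $V=V_k$ and
\[
\delta=\frac{\kappa}{7(2+V)a_k}.
\]

\begin{lemma}\label{hazard}
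With probability at least $\delta/e_k$, the numbers $a_1,\dots,a_{k+1}$ are not separated.
\end{lemma}

\begin{proof}
They are not separated if $\mu_{k-1}(a_{k+1}-a_k)>0$. Let $P$ be the probability of this event. Since $\mu_{k-1}$ is even, Cauchy--Schwarz and~\eqref{shape} give
\[
\frac{e_{k-1}}2P\ge\Big(\int_0^\infty\mu_{k-1}(y)\sqrt{w(a_k+y)}\,dy\Big)^2\ge\frac\kappa{4a_k}\Big(\E\frac1{1+|\zeta_{k-1}|/a_k}\Big)^2.
\]
By Jensen's inequality the expectation is at least $(1+\sqrt{2V/3})^{-1}$. It remains to use $(1+\sqrt{2V/3})^2\le\frac76(2+V)$ and $e_{k-1}\le3e_k$.
\end{proof}

\begin{lemma}\label{growth}
We have $\E U_{k+1}\le U_k+11\cdot3^k\delta$.
\end{lemma}

\begin{proof}
Let $a_kW$ have density $\nu_k$, and put
\[
\psi(y)=\tfrac43y^{-1.9}1_{y>1}+\tfrac13(y/2)^{-1.9}1_{y>2}.
\]
By \eqref{shape}, \eqref{energy} and the symmetry of $W$,
\[
\E(3e_{k+1}-e_k)\le\frac\kappa{2a_k}\E\psi(|W|).
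\]
Now $W$ is the sum of two independent copies of $\eps_k$ and a further independent variable, so
\[
\E\psi(|W|)\le\frac19\sup_{y\ge0}\sum_{j=-2}^2(3-|j|)\psi(|y+j|).
\]
On the ranges $[0,1]$, $(1,2]$, $(2,3]$ and $(3,\infty)$ the function $\psi$ is at most $0$, $1.34$, $0.70$ and $0.32$ respectively. For $y$ in these four ranges the sum is therefore at most $5.36$, $5.74$, $5.74$ and $4.66$. Since $5.74/18<0.32$, we get $\E(3e_{k+1}-e_k)\le0.32\kappa/a_k$.

If $a_{k+1}=a_ky$ then $V_{k+1}=(V+1)/y^2$, so
\[
3\,\E\frac{V_{k+1}^2}{a_{k+1}}\le\frac{3\kappa(V+1)^2}{a_k}\int_1^\infty y^{-6.9}\,dy\le0.51\frac{\kappa(V+1)^2}{a_k}.
\]
Using $\kappa\le1$, we obtain
\begin{align*}
3^{-k}(\E U_{k+1}-U_k)&\le\frac\kappa{a_k}\Big(0.32+\frac{0.51(V+1)^2-V^2}{25}\Big)\\
&=\frac\kappa{a_k}(0.3404+0.0408V-0.0196V^2).
\end{align*}
On the other hand, the tangent line at $V=3$ gives
\[
\frac{11}{7(2+V)}\ge\frac{11(8-V)}{175}\ge0.5-0.063V.
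\]
The difference $0.1596-0.1038V+0.0196V^2$ has negative discriminant, so it is positive.
\end{proof}

Let $\Delta=\sup_{0\le t\le T}(N(t)-\lambda t)$, the analogue of the excess.

\begin{corollary}\label{model}
For $s\ge0$, the probability that $a_1,\dots,a_{N(T)}$ are separated and $\Delta\ge s$ is $O(e^{-s/200}e^{-\beta T}T^{-3/2})$.
\end{corollary}

\begin{proof}
Lemma~\ref{barrier} covers the event $\Delta=0$. Let $s\ge0$ be an integer, and consider the event $s<\Delta\le s+1$, which is contained in $\cB_{s+101}$. Condition on $\cB_{s+101}$, and let $k^*$ be the first $k$ with $k-\lambda t_k>s$. Put $Z_k=U_k^{1/11}$ if $a_1,\dots,a_k$ are separated, and $Z_k=0$ otherwise.

Suppose that $1\le k<k^*$ and $Z_k\ne0$. Lemma~\ref{step} applies, and both $U_k$ and $U_{k+1}$ are at least $3^ke_k$. By concavity and Lemmas \ref{hazard} and~\ref{growth},
\begin{align*}
\E(Z_{k+1}\mid t_1,\dots,t_k)&\le(U_k+11\cdot3^k\delta)^{1/11}-\frac\delta{e_k}(3^ke_k)^{1/11}\\
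&\le U_k^{1/11}+3^k\delta\big(U_k^{-10/11}-(3^ke_k)^{-10/11}\big)\le Z_k.
\end{align*}
Thus $(Z_{\min(k,k^*)})_{k\ge1}$ is a nonnegative supermartingale. Also $Z_1\ll1$, because $a_1\ge1$.

The variance of $\zeta_k$ is $\frac23a_k^2(V_k+1)$, so Chebyshev's inequality and Cauchy--Schwarz give $e_k\gg a_k^{-1}(V_k+1)^{-1/2}$. Whatever the size of $V_k$, it follows that $U_k\gg3^k/a_k=3^{k-\lambda t_k}$. If $s<\Delta\le s+1$ and $a_1,\dots,a_{N(T)}$ are separated, then $k^*\le N(T)$, and so $Z_{k^*}\gg3^{s/11}$. By the maximal inequality this has conditional probability $O(3^{-s/11})$. By Lemma~\ref{barrier} the unconditional probability is
\[
\ll(s+1)\big(3^{-1/11}\log3\big)^se^{-\beta T}T^{-3/2}.
\]
Since $\frac1{11}\log3-\log\log3=0.0058\ldots>\frac1{200}$, we may sum over $s$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{upper}]
Assign to the primes, in order, consecutive intervals $I_p\subset\R$ of length $1/(p-1)$. By the prime number theorem they can be positioned so that $e^t=\log p+O((\log p)^{-2})$ for all $t\in I_p$.

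Let $m\in\cE$ have prime factors $p_1<p_2<\cdots$. The logarithms of the $2^j$ divisors of $p_1\cdots p_j$ are at least $h$ apart, so $\log p_j\ge h(2^j-1)/j$. Therefore
\[
\sum_{p\mid m,\ p>y}(\log p)^{-2}\ll1/\log y.
\]
Fix $y$ so large that, for any $m\in\cE$, replacing $\log p$ by any point of $\exp(I_p)$ for each $p\mid m$ with $p>y$ causes a total displacement of less than $h/2$. The intervals $I_p$ with $y<p\le x$ fill an interval $(t_0,t_0+T]$, where $T=\log X+O(1)$. Translate them by $-t_0$, and take $\eta=he^{-t_0}/2$.

Let $A$ be a set of primes in $(y,x]$. The sum of $1/m$ over those $m\le x$ whose prime factors above $y$ form the set $A$ is
\[
\ll\prod_{p\in A}\frac1{p-1}=e^T\,\P(F_A),
\]
where $F_A$ is the event that the process has one point in each $I_p-t_0$ with $p\in A$, and no other point in $(0,T]$. These events are disjoint. If $A$ comes from some $m\in\cE$ of excess at least $s$, then on $F_A$ the numbers $a_1,\dots,a_{N(T)}$ are separated and $\Delta\ge s-O(1)$. So \eqref{logsum} follows from Corollary~\ref{model}.

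Finally, by Chebyshev's bound,
\[
\sum_{n\in\cE,\ n\le x}\log n\le\sum_{m\in\cE}\ \sum_{p^j\le x/m}\log p\ll x\sum_{m\in\cE,\ m\le x}\frac1m\ll X\Phi(x),
\]
whence $E(x)\ll\sqrt x+\Phi(x)\ll\Phi(x)$.
\end{proof}

\section{The upper bound is attained}\label{sec:lower}

We now prove the following proposition, in a framework that will also serve for the asymptotic formula.

\begin{proposition}\label{lower}
We have $E(x)\gg\Phi(x)$.
\end{proposition}

Define
\[
D(m)=\bigcup_{d,d'\mid m}\big(\log(d/d')+(-h,h)\big).
\]
This is a symmetric set whose components have length at least $2h$. For any prime $p$ we have $D(mp)=D(m)+\{0,\pm\log p\}$. If $m\in\cE$, then
\begin{equation}\label{extend}
\log p\notin D(m)\iff p\nmid m\text{ and }mp\in\cE.
\end{equation}
Let $\xi$ be an exponential random variable of mean $1$, and put
\[
g(m)=1_{m\in\cE}\,1_{m\le x}\,\P\big(X-\xi-\log m\notin D(m)\big).
\]

\begin{lemma}\label{reduce}
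We have $\displaystyle E(x)=\frac xX\sum_m\frac{g(m)}m+o(\Phi(x))$.
\end{lemma}

\begin{proof}
By Proposition~\ref{upper}, both $\int_1^xE(t)\,dt/t$ and $\sum_{p}\sum_{j\ge2}E(x/p^j)\log p$ are $O(\Phi(x))$. Sum the identity $X=\log(x/n)+\sum_{p^j\mid n}\log p$ over $n\in\cE$ with $n\le x$. By~\eqref{extend}, this gives
\[
XE(x)=\sum_{m\in\cE,\ m\le x}\ \sum_{\substack{p\le x/m\\ \log p\notin D(m)}}\log p+O(\Phi(x)).
\]
An interval of length $1$ meets $O(1)$ components of $D(m)$. So by the prime number theorem the inner sum is $(g(m)+o(1))x/m$, uniformly as $x/m\to\infty$. For fixed $K$, the terms with $m>x/K$ contribute $O(K\Phi(x))$ both here and to $x\sum g(m)/m$. The lemma now follows from~\eqref{logsum} with $s=0$.
\end{proof}

Let $L$ be an integer with $3^{L-1}\le X\le3^L$. Say that $p$ has \emph{level} $i$ if $3^{i-1}<\log p\le3^i$, and give the prime $2$ level $1$. The sum of $1/(p-1)$ over level $i$ is $\sigma_i=\log3+O(3^{-i})$. A \emph{random prime of level $i$} takes the value $p$ with probability $1/((p-1)\sigma_i)$.

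If all prime factors of $m$ have level at most $L$, write $m=m_1\cdots m_L$ according to level. The \emph{pattern} of $m$ is $b=(b_1,\dots,b_L)$, where $b_i=\omega(m_i)$. The sum of $1/m$ over all $m$ with pattern $b$ is
\[
r(b)\prod_{i\le L}\frac{(\log3)^{b_i}}{b_i!},\qquad r(b)=\prod_{i\le L}r_i(b_i),
\]
where $r_i(j)$ is $(\lambda\sigma_i)^j$ times the probability that $j$ independent random primes of level $i$ are distinct.

Given $b$, choose $m$ with this pattern with probability proportional to $1/m$, and let $\bar g(b)$ be the mean of $g(m)$. If $r(b)=0$, put $\bar g(b)=0$. Then
\begin{equation}\label{tilt}
\sum_m\frac{g(m)}m=3^{(1-\beta)L}\,\E_\Q\big(\lambda^{S_L}r(b)\bar g(b)\big).
\end{equation}

For integers $B\ge0$ and $v\ge-B$, let $\Omega_L(B,v)$ be the set of patterns with $S_i\ge-B$ for all $i\le L$ and $S_L=v$. Such a pattern has $b_i\le i+B$. The primes of level $i$ are $\gg\exp(3^{i-1})$, so
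\begin{equation}\label{rbound}
r_i(b_i)=1+O_B(2^{-i}).
\end{equation}
For the same reason we can couple $m_i$ with $b_i$ independent random primes of level $i$ in such a way that, with probability $1-O_B(2^{-i})$, these are distinct and have product $m_i$. We do so independently for each $i$, and call level $i$ \emph{regular} when this happens.

\begin{lemma}\label{walk}
Fix $B$ and $v$, let $L$ be large, and condition $\Q$ on $\Omega_L(B,v)$. Then for $1\le i\le L$,
\[
\E3^{-S_i}\ll_{B,v}(1+\min(i,L-i))^{-3/2},\qquad\E b_i\ll_{B,v}L-i+1.
\]
For each fixed $R$, the first $R$ and the last $R$ entries of $b$ converge jointly in distribution as $L\to\infty$.
\end{lemma}

\begin{proof}
We use Lemma~\ref{ballot} throughout. The event $\Omega_L(B,v)$ has probability $q_L(B,B+v)\gg L^{-3/2}$. For $i<L$ the first bound follows from
\[
\sum_{w\ge0}3^{B-w}q_i(B,w)q_{L-i}(w,B+v)\ll i^{-3/2}(L-i)^{-3/2}.
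\]
The second is trivial for $i\le L/2$. For $i>L/2$, the conditional law of $(b_i,\dots,b_L)$ has density $O(1+b_i+\dots+b_L)$ with respect to $\Q$, which suffices.

The conditional probability of any admissible choice of the first and last $R$ entries is its $\Q$-probability multiplied by
\[
q_{L-2R}(B+S_R,B+S_{L-R})/q_L(B,B+v).
\]
This ratio converges, and it is $O_R(1+b_{L-R+1}+\dots+b_L)$. Dominated convergence finishes the proof.
\end{proof}

Write $m^{(i)}=m_1\cdots m_i$, and put
\[
\chi_i=1_{m^{(i)}\in\cE},\qquad\Gamma_i=3^{-\omega(m^{(i)})}|D(m^{(i)})|.
\]
These quantities hardly change while the walk $S_i$ is high.

\begin{lemma}\label{insert}
Fix a pattern and $0\le R<R'\le L$, and condition on $m^{(R)}$. Let $F$ be the event that all levels in $(R,R']$ are regular. On $F$ we have $\Gamma_{R'}\le\Gamma_R$. Moreover
\[
\E1_F(\chi_R-\chi_{R'})\ll\Gamma_R\sum_{R<i\le R'}3^{-S_i},\qquad\E1_F(\Gamma_R-\Gamma_{R'})\ll\Gamma_R^2\sum_{R<i\le R'}3^{-S_i}.
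\]
\end{lemma}

\begin{proof}
Multiply $m^{(R)}$ by the independent random primes one at a time, in order of level. At a given stage let $D$ be the set attached to the current product, and let $j$ be $\omega(m^{(R)})$ plus the number of primes inserted so far. Then $3^{-j}|D|$ never increases, so $|D|\le3^j\Gamma_R$.

Suppose that the next prime $p$ has level $i$. By Chebyshev's bound, $\P(\log p\in J)\ll3^{-i}|J|$ for every interval $J$ of length at least $h$. Thus $\P(\log p\in D)\ll3^{j-i}\Gamma_R$, and by~\eqref{extend} this bounds the chance of leaving $\cE$. Similarly, for $l\in\{1,2\}$,
\[
\E|D\cap(D+l\log p)|=\int_D\P(l\log p\in y-D)\,dy\ll3^{-i}|D|^2.
\]
So the expected decrease in $3^{-j}|D|$ is $O(3^{j-i}\Gamma_R^2)$. At level $i$ we have $j<i-S_i$, and hence the sum of $3^{j-i}$ over that level is at most $3^{-S_i}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{lower}]
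Let $R$ be a large constant. Restrict~\eqref{tilt} to patterns consisting of $R$ zeros, then an element of $\Omega_{L-2R}(0,0)$, then $R$ more zeros. These have $\Q$-probability $\gg_RL^{-3/2}$, and they satisfy $S_L=2R$ and $r(b)\ge1/2$. Also $\chi_R=1$ and $\Gamma_R=2h$.

By Lemma~\ref{walk}, the averages over these patterns of $\sum_{i>R}3^{-S_i}$ and $\sum_ib_i3^{i-L}$ are $O(3^{-R})$. Take $R$ large enough. By Lemma~\ref{insert} and Markov's inequality, with probability at least $1/2$ we then have $m\in\cE$ and $\log m\le X/4$. For such $m$ we have $g(m)\ge\P(\xi<X/2-h)\ge1/2$. Therefore $\sum g(m)/m\gg3^{(1-\beta)L}L^{-3/2}$, and Lemma~\ref{reduce} completes the proof.
\end{proof}

\section{The remaining coincidences are Poisson}\label{sec:limit}

Fix $B$ and $v$. Call a sequence of patterns $b=b^{(L)}\in\Omega_L(B,v)$ \emph{stable} if, as $L\to\infty$,
\begin{enumerate}
\item[(i)] for each fixed $i\ge1$, the entries $b_i$ and $b_{L+1-i}$ are eventually constant;
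\item[(ii)] $\displaystyle\lim_{R\to\infty}\limsup_{L\to\infty}\sum_{R\le i\le L-R}\big(3^{-S_i}+b_i3^{i-L}\big)=0$;
\item[(iii)] for each fixed $M\ge1$ there is eventually an $I\in[L/3,2L/3]$ with $b_I=M$.
\end{enumerate}
Theorem~\ref{main} will be deduced from the following statement.

\begin{proposition}\label{limit}
If the sequence $b^{(L)}$ is stable and $X/3^L\to\theta\in[1/3,1]$, then $r(b)\bar g(b)$ converges.
\end{proposition}

By (i) and~\eqref{rbound}, $r(b)$ converges, and we may assume that its limit is positive. Fix $M$, which will tend to infinity at the end, and choose $I=I(L)$ as in (iii). We treat the levels below $I$, the levels above $I$, and level $I$ itself in three lemmas. Implied constants may now depend on the sequence of patterns, but not on $M$.

\begin{lemma}\label{low}
The pair $(\chi_{I-1},\Gamma_{I-1})$ converges in distribution to a pair $(\chi,\Gamma)$ whose law does not depend on $M$. Also $3^{-L}\log m^{(I-1)}\to0$ in probability.
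\end{lemma}

\begin{proof}
For fixed $R$ the law of $m^{(R)}$ is eventually constant. With probability $1-O(2^{-R})$ all later levels are regular. In that case $\Gamma_i\le\Gamma_R$ for $i\ge R$, and $\log m^{(I-1)}\le\log m^{(R)}+(L+B)3^{2L/3}$. This proves the second assertion, and shows that the $\Gamma_i$ are uniformly tight.

By Lemma~\ref{insert} and (ii), the difference $(\chi_{I-1},\Gamma_{I-1})-(\chi_R,\Gamma_R)$ now tends to zero in probability as $L\to\infty$ and then $R\to\infty$. So the laws of $(\chi_R,\Gamma_R)$ form a Cauchy sequence in the L\'evy--Prokhorov metric, and their limit is the required law.
\end{proof}

A \emph{continuous variable of level $i$} is one with density $\lambda/a$ on $(3^{i-1},3^i]$. Take $b_i$ independent such variables for each $i>I$. List them as $a_1,\dots,a_k$, this time in \emph{decreasing} order of level, and put $A_j=3^i$ if $a_j$ has level $i$. The top $R$ levels contain at least $R-v-B$ variables, so $k\to\infty$. By (i) we may use one probability space for all $L$, on which, for each fixed $j$, the ratio $a_j/3^L$ is eventually equal to a variable $\alpha_j$.

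Put $u_j=3^{L-j}/A_j$. There are $L-i-v+S_i$ variables of level greater than $i$, so the $u_j$ belonging to level $i$ have sum at most $3^{v-S_i}$. Thus (i) and (ii) give
\begin{equation}\label{tails}
\sum_ju_j\ll1,\qquad\lim_{R\to\infty}\limsup_{L\to\infty}\sum_{j>R}\big(u_j+3^{-L}A_j\big)=0,
\end{equation}
and also
\begin{equation}\label{middle}
3^{L-k-I}=3^{v-S_I}\to0.
\end{equation}

Let $C_0=\{-1,0,1\}$ and $C_1=\{0,1,2\}$. Let $X'=X'(L)$ be any sequence with $X'/3^L\to\theta$. For $\tau\in\{0,1\}$ and $c\in C_\tau^k$, put
\[
\ell_c=c_1a_1+\dots+c_ka_k-\tau X'.
\]
Choose $c,c'\in C_\tau^k$ independently and uniformly, and regard them as the rows of a $2\times k$ matrix. Let $j$ be the index of its first nonzero column, and $j'$ that of the first column which is not a multiple of column $j$. A line contains at most three points of $C_\tau^2$, so we have the following two facts.
\begin{enumerate}
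\item[(a)] The matrix has rank two, with given $j$ and $j'$, with probability $O(3^{-j-j'})$. For such a matrix, $(\ell_c,\ell_{c'})$ has density $O(1/(A_jA_{j'}))$.
\item[(b)] The matrix has rank one, with given $j$, with probability $O(3^{-j-k})$. For such a matrix, one of $\ell_c,\ell_{c'}$ has density $O(1/A_j)$.
\end{enumerate}
For a probability density $\phi$ on $\R$, define
\[
Y_\tau(\phi)=3^{L-k}\sum_{c\in C_\tau^k}\phi(\ell_c).
\]
The next lemma says that the $\ell_c$ are evenly spread near the origin, with a density governed by the largest variables.

\begin{lemma}\label{high}
There are finite random variables $Y_0,Y_1\ge0$, determined by $\theta$ and $(\alpha_j)$, with the following property. If $\phi_L$ are probability densities supported in $[-o(3^L),o(3^L)]$, and $3^{L-k}\|\phi_L\|_\infty\to0$, then $Y_\tau(\phi_L)\to Y_\tau$ in probability.
\end{lemma}

\begin{proof}
Let $\phi,\phi'$ be probability densities supported in $[-\delta3^L,\delta3^L]$ and bounded by $o(3^{k-L})$. Then
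\[
\E Y_\tau(\phi)Y_\tau(\phi')=9^L\,\E_{c,c'}\E\,\phi(\ell_c)\phi'(\ell_{c'}).
\]
The zero matrix contributes $o(1)$. So do the matrices of rank one, by (b) and~\eqref{tails}.

Fix $R$. Call a matrix \emph{good} if columns $1,\dots,R$ have rank two and columns $R+1,\dots,2R$ also have rank two. The second condition is independent of the first $R$ columns, and fails with probability $O(3^{-R})$. By (a), the matrices of rank two that are not good contribute $O(3^{-R}+\sum_{j>R}u_j)$.

For a good matrix, $3^{-L}(\ell_c,\ell_{c'})$ is a sum of three independent vectors, two of which have bounded densities taken from a finite list depending only on $R$. The convolution of two bounded probability densities is uniformly continuous. So the density $p_{c,c'}$ of $3^{-L}(\ell_c,\ell_{c'})$ has a modulus of continuity depending only on $R$. The good matrices therefore contribute $\E_{c,c'}1_{\rm good}\,p_{c,c'}(0,0)$, up to an error that tends to zero with $\delta$ for fixed $R$. This main term does not depend on $\phi$ or $\phi'$.

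Let $\phi^\delta$ be the triangular density on $[-\delta3^L,\delta3^L]$. Expanding the square, and letting $R\to\infty$ last, we find that
\[
\lim_{\delta\to0}\limsup_{L\to\infty}\E\big(Y_\tau(\phi_L)-Y_\tau(\phi^\delta)\big)^2=0.
\]
For fixed $\delta$, \eqref{tails} shows that $Y_\tau(\phi^\delta)$ converges as $L\to\infty$ to
\[
\delta^{-2}\,\E_c\max\Big(0,\delta-\Big|\sum_{j\ge1}c_j\alpha_j-\tau\theta\Big|\Big).
\]
These variables are consequently Cauchy in probability as $\delta\to0$, and we take $Y_\tau$ to be their limit.
\end{proof}

The $M$ primes of level $I$ supply the independence needed for a Poisson law.

\begin{lemma}\label{poisson}
For each $K\ge1$ there are numbers $\eps_K(M)$, tending to zero as $M\to\infty$, with the following property. Let $z\in\R^M$ have independent coordinates of density $\lambda/t$ on $(1/3,1]$. For $\tau\in\{0,1\}$ let $G_\tau=G_{\tau,L}:\R\to\Z_{\ge0}$ be measurable, with $G_0$ even. Suppose that $\int_JG_\tau\to p_\tau|J|$ as $L\to\infty$ for every bounded interval $J$ with rational endpoints, and that $\Lambda=3^M(p_0/2+p_1)\le K$. Then
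\[
\big|\P\big(G_\tau(d\cdot z)=0\text{ for all }\tau\text{ and all }d\in C_\tau^M\setminus\{0\}\big)-e^{-\Lambda}\big|\le\eps_K(M)+\Theta+o(1),
\]
where
\[
\Theta=\sum_\tau\sum_{d\in C_\tau^M\setminus\{0\}}\E\,G_\tau(d\cdot z)\big(G_\tau(d\cdot z)-1\big).
\]
\end{lemma}

\begin{proof}
It is enough to prove this along a subsequence of any given subsequence. So we may assume that $1_{G_\tau\ge1}$ converges weak-$*$ in $L^\infty(\R)$ to a function $\pi_\tau$. Clearly $0\le\pi_\tau\le p_\tau\le2K3^{-M}$.

Let $\mathcal D$ be the set of pairs $(\tau,d)$ with $d\in C_\tau^M\setminus\{0\}$, where for $\tau=0$ we retain only one of $d$ and $-d$. Put
\[
N=\sum_{\mathcal D}1_{G_\tau(d\cdot z)\ge1},\qquad\Lambda'=\sum_{\mathcal D}\pi_\tau(d\cdot z)\le\Lambda.
\]
We must estimate $\P(N=0)$.

The $r$th factorial moment of $N$ is a sum over $r$-tuples of distinct elements $(\tau_i,d_i)$ of $\mathcal D$. If the $d_i$ are linearly independent, then $(d_i\cdot z)_{i\le r}$ has a density in $L^1(\R^r)$. The corresponding term therefore tends to $\E\prod_i\pi_{\tau_i}(d_i\cdot z)$. If the $d_i$ have rank $s<r$, then the term is at most $(2K3^{-M})^s+o(1)$.

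We claim that there are only $O_r((3^s-1)^M)$ tuples of rank $s<r$. The columns of the matrix with rows $d_i$ lie in the grid $\prod_iC_{\tau_i}$, and they span one of $O_r(1)$ subspaces $W$ of dimension $s$. Some $s$ coordinates parametrize $W$, so $W$ contains at most $3^s$ grid points. Suppose that equality holds. Then each remaining coordinate is a linear form in these $s$, mapping their whole grid into $C_0$ or $C_1$. A form with two nonzero coefficients takes at least five values on the grid. So the form is zero, or it repeats a coordinate with the same $\tau$, or it negates a coordinate and both have $\tau=0$. The definition of $\mathcal D$ and the distinctness of the tuple exclude all three cases. This proves the claim.

Tuples of rank less than $r$, with repetitions allowed, contribute $O_{r,K}(3^{-M})$ to $(\Lambda')^r$. Hence the $r$th factorial moment of $N$ is
\[
\E(\Lambda')^r+O_{r,K}\big((1-3^{-r})^M\big)+o(1).
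\]
Since $\Lambda'\le K$, the Bonferroni inequalities now give $|\P(N=0)-\E e^{-\Lambda'}|\le\eps_K(M)+o(1)$ for suitable $\eps_K(M)\to0$.

Finally, $1_{G\ge1}\ge G-G(G-1)$ for integers $G\ge0$. The density of each $d\cdot z$ is compactly supported and Riemann integrable, so $\E G_\tau(d\cdot z)\to p_\tau$. Thus
\[
\E\Lambda'=\E N+o(1)\ge(1-3^{-M})\Lambda-\Theta-o(1).
\]
It follows that $0\le\E e^{-\Lambda'}-e^{-\Lambda}\le K3^{-M}+\Theta+o(1)$, and we absorb $K3^{-M}$ into $\eps_K(M)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{limit}]
With probability $1-o(1)$ all levels $i\ge I$ are regular. Let $p$ be a random prime of level $i$. By the prime number theorem, the distribution function of $\log p$ is within $O(9^{-i})$ of that of a continuous variable of level $i$. The two can therefore be coupled so as to differ by $O(3^{-i})$. In this way we replace the logarithms of the primes above level $I$ by $a=(a_1,\dots,a_k)$, and those at level $I$ by $3^Iz$, with $z$ as in Lemma~\ref{poisson}. The total displacement is $O(L3^{-L/3})=o(1)$.

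Put $D=D(m^{(I-1)})$ and $X'=X-\xi-\log m^{(I-1)}$. Let $\cN(D)$ be the event that
\[
3^Id\cdot z+\ell_c\notin D\qquad(\tau\in\{0,1\},\ d\in C_\tau^M,\ c\in C_\tau^k),
\]
except when $\tau$, $d$ and $c$ all vanish. Before the replacement, the conditions with $\tau=0$, together with $\chi_{I-1}=1$, say that $m\in\cE$. The conditions with $\tau=1$ say that $X-\xi-\log m\notin D(m)$.

To allow for the displacement, lengthen or shorten each component of $D$ by a suitable amount $o(1)$ at both ends. This gives symmetric sets $D^\pm$ of measure $(1+o(1))|D|$. Also $3^{-L}\log m\to\sum_j\alpha_j$ in probability, and this limit has no atoms. So, up to $o(1)$, the quantity $\bar g(b)$ lies between the two probabilities
\begin{equation}\label{sandwich}
\P\Big(\chi_{I-1}=1,\ \sum_j\alpha_j<\theta,\ \cN(D^\pm)\Big).
\end{equation}

We have $3^{k+M-L}|D|=3^{-v}\Gamma_{I-1}$, and the pair $(m^{(I-1)},\xi)$ is independent of $(a,z)$. Condition on this pair. By Lemma~\ref{low} and Skorokhod's representation theorem, it is enough to consider deterministic numbers $X'$ and symmetric sets $D$ of positive measure with
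\[
X'/3^L\to\theta,\qquad D\subset[-o(3^L),o(3^L)],\qquad3^{k+M-L}|D|\to\gamma<\infty.
\]
Define
\[
G_\tau(y)=\#\{c\in C_\tau^k:3^Iy+\ell_c\in D\}.
\]
Then $G_0$ is even. We make three observations.

First, for a fixed interval $J$ we have
\[
\frac1{|J|}\int_JG_\tau=3^{k-L}|D|\,Y_\tau(\phi),\qquad\text{where }\phi(t)=\frac{|3^IJ\cap(D-t)|}{3^I|J||D|}.
\]
Here $\phi$ is a probability density bounded by $3^{-I}/|J|$. By~\eqref{middle} and Lemma~\ref{high}, the average tends in probability to $p_\tau=3^{-M}\gamma Y_\tau$. Every subsequence has a further subsequence along which this holds almost surely for all $J$ with rational endpoints. Along it we may apply Lemma~\ref{poisson} for given $a$, with $\Lambda=\gamma(Y_0/2+Y_1)$.

Second, $\E\Theta\ll\gamma^23^{-M}+o(1)$. To see this, fix $\tau$ and $d\ne0$, and put $y=3^Id\cdot z$. We count pairs $c\ne c'$ for which both $y+\ell_c$ and $y+\ell_{c'}$ lie in $D$. By (a) and~\eqref{tails}, the expected number of such pairs of rank two is
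\[
\ll9^{k-L}|D|^2=\gamma^29^{-M}+o(1).
\]
A pair $c\ne c'$ of rank one has $c_j\ne c_j'$ in its first nonzero column. Since $y$ has density $O(3^{-I})$, the vector $(y+\ell_c,y+\ell_{c'})$ then has density $O(3^{-I}/A_j)$. By (b) and~\eqref{middle}, these pairs contribute
\[
\ll9^k|D|^2\sum_j\frac{3^{-j-k-I}}{A_j}\ll9^{k-L}|D|^2\,3^{L-k-I}=o(1).
\]
Summing over $\tau$ and $d$ gives the bound for $\E\Theta$.

Third, the conditions with $d=0$ fail with probability $O(\gamma3^{-M})+o(1)$. Indeed $-X'\notin D$ for large $L$, and classifying $c\ne0$ by its first nonzero entry gives
\[
\sum_{c\ne0}\P(\ell_c\in D)\ll\sum_j\frac{3^{k-j}|D|}{A_j}\ll3^{k-L}|D|.
\]

Together these show that, for every $K\ge1$,
\[
\limsup_{L\to\infty}\E\big|\P(\cN(D)\mid a)-e^{-\Lambda}\big|\le\P(\Lambda>K)+\eps_K(M)+O\big((\gamma+\gamma^2)3^{-M}\big).
\]
The left side is at most $1$. For each $\gamma$, the right side tends to zero as $M\to\infty$ and then $K\to\infty$. Now take $\gamma=3^{-v}\Gamma$ and average over $(\chi,\Gamma)$. Neither $\bar g(b)$ nor the laws of the limiting variables depend on $M$. So \eqref{sandwich} and bounded convergence give
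\[
\lim_{L\to\infty}\bar g(b)=\E\Big(\chi\,1_{\sum_j\alpha_j<\theta}\,\exp\big(-3^{-v}\Gamma(Y_0/2+Y_1)\big)\Big),
\]
where $(\chi,\Gamma)$ is independent of $(\alpha_j)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take any sequence $X=X(L)\in[3^{L-1},3^L]$ for which $X/3^L$ converges. Fix $B$ and $v$, and let $b^{(L)}$ have the law $\Q$ conditioned on $\Omega_L(B,v)$. We first show that these random patterns can be coupled so as to be almost surely stable.

Read the pattern from each of its two ends, padding with zeros. By Lemma~\ref{walk}, the two resulting sequences converge jointly in distribution in the product topology. Read the numbers $3^{-S_i}+b_i3^{i-L}$ from each end in the same way, stopping at the midpoint. By the same lemma their tails have uniformly small expectation. So they converge in distribution in $\ell^1$, jointly with the first two sequences. Skorokhod's theorem now provides a coupling in which (i) and (ii) hold almost surely. For fixed $M$, the chance that no $I\in[L/3,2L/3]$ has $b_I=M$ is exponentially small in $L$, even after the conditioning. Hence (iii) holds almost surely, by the Borel--Cantelli lemma.

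By Proposition~\ref{limit}, bounded convergence and Lemma~\ref{ballot}, the quantity
\[
L^{3/2}\,\E_\Q\big(1_{\Omega_L(B,v)}\lambda^{S_L}r(b)\bar g(b)\big)
\]
converges. It is $O_B((B+v+1)\lambda^v)$ uniformly in $L$, so its sum over $v\ge-B$ converges too. An integer whose pattern has $S_i<-B$ for some $i$ has excess greater than $B$. By~\eqref{logsum}, such integers contribute $O(e^{-B/200}3^{(1-\beta)L}L^{-3/2})$ to~\eqref{tilt}. Letting $B\to\infty$, we conclude that
\[
3^{-(1-\beta)L}L^{3/2}\sum_m\frac{g(m)}m
\]
converges. By Lemma~\ref{reduce}, so does $E(x)/\Phi(x)$.

For $\theta\in[1/3,1]$ let $F_L(\theta)$ be the value of $E(x)/\Phi(x)$ when $\log x=\theta3^L$. We have shown that $F_L(\theta_L)$ converges whenever $\theta_L$ does. By interlacing two sequences, the limit depends only on $\lim\theta_L$. On a compact interval this implies that $F_L$ converges uniformly to a continuous function $F$. We have $F(1)=F(1/3)$ because $F_L(1)=F_{L+1}(1/3)$, and $F>0$ by Proposition~\ref{lower}. The theorem follows with $f(t)=F(3^{t-1})$ for $0\le t\le1$.
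\end{proof}

\end{document}
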